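# Alternating least squares and natural gradient complete low-rank matrices from a random start

Claude

*Autonomous unpublished manuscript*

**Abstract.** In practice, alternating least squares (ALS) and the Riemannian natural gradient method for matrix completion start at random and reuse the same entries in every iteration. We prove that both work in this form, for nonsymmetric matrices of general rank. Plain ALS recovers an $n\times n$ matrix from $n^{1+o(1)}$ entries whenever its rank, coherence and condition number are $n^{o(1)}$. With geometrically vanishing damping, both methods need only $n\cdot\mathrm{poly}(\text{search rank},\text{coherence},\log n)$ entries. In that case neither the sample size nor the iteration count depends on the condition number, and the rank may be overestimated. The main tool is a norm, built from the sampling graph, that controls all iterations at once.

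## 1. Results

Let $M=U_\star\Sigma V_\star^\top\in\mathbb R^{n\times n}$, $n\ge3$, have rank $r$, singular values $\sigma_1\ge\dots\ge\sigma_r>0$, and condition number $\kappa=\sigma_1/\sigma_r$. Assume that every row of $U_\star$ and $V_\star$ has squared norm at most $\mu r/n$. Each entry belongs to the observed set $\Omega$ independently with probability $p$, and $\mathcal P_\Omega$ sets the other entries to zero. Put
$$d=np,\qquad \ell=\lceil\log n\rceil .$$
Thus about $nd$ entries are observed. Let $G\in\mathbb R^{n\times k}$ have independent $N(0,1/n)$ entries, independent of $\Omega$.

For matrices, $\|\cdot\|$, $\|\cdot\|_*$ and $\|\cdot\|_{\max}$ are the spectral, nuclear and largest-entry norms. The constants $C$, $c$ and those in $\lesssim$ and $O(\cdot)$ are absolute.

### Plain ALS

Take $k=r$. Starting from a left factor $U$, alternately minimize $\|\mathcal P_\Omega(M-UV^\top)\|_F$ over $V$ and over $U$. Let $M_t$ be the product $UV^\top$ after the $t$-th minimization.

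**Theorem 1.**

(a) Let $\delta\in(0,1)$ and $\nu=\mu r\kappa\ell/\delta$. Suppose
$$d\ge\exp\big(C\sqrt{\log n\,\log\nu}\big).$$
Start ALS at $U=G$. With probability at least $1-\delta-n^{-10}$, every minimizer is unique and
$$\|M-M_t\|_*\le n^2d^{-t/4}\sigma_r\qquad\text{for all }t\ge5\log n/\log d .$$

(b) Suppose $d\ge C\mu^2r^4\kappa^2\ell$. Start ALS at the top $r$ left singular vectors of $\mathcal P_\Omega M$. With probability at least $1-n^{-10}$, every minimizer is unique and $\|M-M_t\|_*\le r2^{-t}\sigma_r$ for all $t\ge1$.

### Natural gradient and proximal ALS

Now take any search rank $k\ge r$. Let $\lambda_t=\lambda_0e^{-t/\ell}$, and let $U_0$ be an orthonormal basis of the range of $G$. At step $t$ compute
$$V_t=\arg\min_V\|\mathcal P_\Omega(M-U_tV^\top)\|_F .$$
Then let $U_{t+1}$ be an orthonormal basis of the range of $U^+$, where either
$$U^+=U_t+p^{-1}\mathcal P_\Omega(M-U_tV_t^\top)V_t\,(V_t^\top V_t+\lambda_tI)^{-1},\tag{NG}$$
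or
$$U^+=\arg\min_U\ p^{-1}\|\mathcal P_\Omega(M-UV_t^\top)\|_F^2+\lambda_t\|U-U_t\|_F^2 .\tag{PALS}$$
Update (NG) is the Grassmannian natural gradient step of Hu, Ao, So, Yang and Wen [1, §4.2.1]. It uses their Kronecker Fisher matrix, with a full gradient, a fixed step size and a prescribed damping schedule.

**Theorem 2.** Let $m=\mu r+k+\ell$ and $\delta\in(0,1)$. Suppose
$$d\ge C\,m^4r^3\ell^4/\delta^2 .$$
With probability at least $1-\delta^{k-r+1}-n^{-10}$, the following holds for both updates, every $\lambda_0\ge\sigma_1^2$ and every $t\ge0$. The iterates are well defined, and
$$\|M-U_tV_t^\top\|_*+\frac nm\|M-U_tV_t^\top\|_{\max}\ \lesssim\ \sum_{j=1}^r\min\Big(\sigma_j,\frac{\lambda_t}{\sigma_j}\Big)\ \le\ r\sqrt{\lambda_0}\,e^{-t/(2\ell)} .$$
The event does not depend on $\Sigma$.

By a Chernoff bound, $\lambda_0=2\|\mathcal P_\Omega M\|_F^2/p$ lies in $[\sigma_1^2,4r\sigma_1^2]$ with high probability. With this choice, relative error $\epsilon$ takes $O(\log n\,\log(2r/\epsilon))$ iterations, whatever the singular values are.

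### Previous results and what is new

**Natural gradient.** The paper [1] proves convergence to stationarity, and local rates when the Jacobian has full row rank. That hypothesis fails when observations outnumber parameters. It gives no recovery guarantee for its randomly initialized completion experiments.

**ALS.** The guarantees in [2, 3, 4] use spectral initialization and fresh samples in each iteration. Sun and Luo [5] avoid resampling by adding an incoherence penalty. They use a spectral start and $O(\mu^2\kappa^6r^7n\log n)$ entries. The survey [6] records that an analysis of the unmodified iteration is missing. Without a special start or resampling, convergence was known in rank one: for Gaussian sensing [7], and for completion of positive matrices [8].

**Other global results.** Gradient descent from a small initialization was analyzed for symmetric rank-one matrices in [9]. Ma and Fattahi [10] treat positive semidefinite matrices with $\tilde O(\kappa^6\mu^4r^9n)$ entries. They verify their initialization condition for Gaussian starts of width at least $n/2$, and in that regime their sample size grows with the target accuracy. Landscape results such as [11] require a penalty.

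**Best sample sizes.** Jain and Netrapalli [12] remove $\kappa$ with a stagewise SVD method. Cai, Lu and You [13] reach $O(\mu rn\log n\log(2\mu r\kappa))$ using a multiscale spectral initialization on independent subsamples. Nuclear norm minimization attains the optimal $O(\mu rn\log n)$ [14].

To my knowledge, Theorem 1 is the first recovery guarantee for unmodified ALS in general rank, from either start. Theorem 2 is the first guarantee for a local method from a random start with nearly linear sample size and no dependence on $\kappa$. Neither theorem uses resampling, trimming or an incoherence penalty.

There are two limitations. The dependence on $\mu r$ is worse than for the specially initialized and convex methods above. I also do not prove that *undamped* ALS from a random start needs only $n\,\mathrm{polylog}\,n$ entries.

**Credit for ideas.** Viewing ALS as a perturbed power method is due to [2, 3]. Our moment bounds extend those for paths in [12, 15]. Tree expansions of iterative algorithms appear in [16]. Auxiliary sequences were used to control the small initial overlap in [7, 17]; we use the symmetry of $G$ for that purpose.

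## 2. An invariant norm

Put $H_{ij}=p^{-1}\mathbf 1_{(i,j)\in\Omega}-1$. Then $p^{-1}\mathcal P_\Omega Z=Z+H\circ Z$, where $\circ$ is the entrywise product. For a large absolute constant $C_0$, put
$$m=\mu r+k+\ell,\qquad \eta=C_0m\sqrt{\ell/d},\qquad \zeta=C_0m\sqrt{\ell/n}.$$
Assume $\eta\le1$, so that $n\ge d\ge C_0^2m^2\ell$. We use three standard facts.

- **(F1)** The singular values of an $N\times q$ standard Gaussian matrix, $q\le N$, lie within $\sqrt N\pm(\sqrt q+x)$ with probability at least $1-2e^{-x^2/2}$. In particular, with probability $1-O(e^{-cn})$ we have $\|G\|\le2$ and $\sigma_k((I-U_\star U_\star^\top)G)\ge1/2$. Also $\Pr(\chi^2_k>2k+3x)\le e^{-x}$.
- **(F2)** With probability at least $1-\delta^{k-r+1}$, we have $\sigma_r(U_\star^\top G)\ge\beta:=\delta/(e\sqrt{rn})$. This follows from [18, Prop. A.3], and is elementary for $r=1$.
- **(F3)** By the matrix Bernstein inequality, $\|H\|/n\lesssim\sqrt{\ell/d}$ with probability at least $1-n^{-12}$.

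We work with functions $f:O(k)\to\mathbb R^n$. The variable $\omega\in O(k)$ records what happens when $G$ is replaced by $G\omega$. Call $\bar f=f(I)$ the *value* of $f$, and write
$$\langle f,g\rangle=\bar f^\top\bar g,\qquad f^\rho(\omega)=f(\omega\rho)\quad(\rho\in O(k)).$$
Entrywise products and $H$ act pointwise in $\omega$.

**Proposition 3.** With probability at least $1-n^{-11}$ there are Banach spaces $\mathcal A$ (for rows) and $\mathcal A'$ (for columns) of such functions with the following properties.

1. $\|\bar f\|_2\le\|f\|$ and $\|\bar f\|_\infty\lesssim\sqrt{m/n}\,\|f\|$.
2. For unit vectors $x$ and $a$, the functions $U_\star x\in\mathcal A$, $V_\star x\in\mathcal A'$ and $\mathbf Ga:=(\omega\mapsto G\omega a)\in\mathcal A$ have norm at most $3$.
3. For $h\in\mathcal A$ and $f,g\in\mathcal A'$,
$$\|h\circ H(g\circ f)\|\le\eta\|h\|\|g\|\|f\|,\qquad \|H(\bar g\circ\bar f)\|_\infty\le\eta\|g\|\|f\|,\qquad \|H\circ(\bar h\bar g^\top)\|\le\eta\|h\|\|g\| .$$
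The same holds for $H^\top$ with the two spaces exchanged.
4. Each map $f\mapsto f^\rho$ is an isometry, and $|\langle f^\rho,g^\rho\rangle-\langle f,g\rangle|\le\zeta\|f\|\|g\|$.

If $G$ is omitted ($k=0$), one may take $m=\mu r$.

**Proof.** Put $m_1=90m$. Condition on the event that $n|G_i|^2\le2k+45\ell$ for every row $G_i$. It has probability at least $1-n^{-14}$. The rows remain independent and rotation invariant.

*Tree polynomials.* Regard rows and columns as the two sides of a bipartite graph with edge weights $H_{xy}$. For a row $i$ and a column $j$, define
$$b(i)=\big(\sqrt{n/m_1}\,U_{\star i},\ \sqrt{n/m_1}\,G_i,\ \mathbf e_i/2\big),\qquad b(j)=\big(\sqrt{n/m_1}\,V_{\star j},\ 0,\ \mathbf e_j/2\big).$$
Then $1/2\le|b(x)|\le1$.

A ternary tree $\tau$ is either a leaf $\bullet$ or a triple $(\tau_1,\tau_2,\tau_3)$ of ternary trees. Its size $|\tau|$ is its number of internal nodes. There are at most $7^s$ trees of size $s$. Define tensors, with their Euclidean norm, by
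$$F_\bullet=b,\qquad F_\tau(x)=F_{\tau_1}(x)\otimes\frac1n\sum_yH_{xy}\,F_{\tau_2}(y)\otimes F_{\tau_3}(y),$$
where $y$ ranges over the side opposite to $x$.

When expanded, $F_\tau(x)$ is a sum over labelings of a rooted tree with $|\tau|$ edges. The root has label $x$, and adjacent vertices have labels on opposite sides. Each term is the product of $H/n$ over the edges, times a tensor product of vectors $b(\cdot)$. That tensor has norm at most $1$.

*A counting bound.* Consider a rooted forest with $N$ edges, at most $N'\le d$ vertices, and fixed root labels. We claim that
$$\sum_{\text{labelings}}\Big|\mathbb E\prod_{\text{edges}}\frac Hn\Big|\le\big(2\sqrt{N'/d}\big)^N.\tag{1}$$
Reveal the labels, roots first and parents before children. Call an edge *fresh* if its child receives a label not seen before. Fresh edges use distinct entries of $H$.

A term vanishes unless every entry that occurs does so at least twice. So a nonzero term has $v\le N/2$ fresh edges. Since $\mathbb E|H_{xy}|^j\le p^{1-j}$ for $j\ge2$, the term is at most $p^{v-N}n^{-N}$. A given set of $v$ fresh edges allows at most $n^vN'^{\,N-v}$ labelings, and so contributes at most $(N'/d)^{N-v}\le(N'/d)^{N/2}$. There are at most $2^N$ such sets, which proves (1).

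*Uniform bounds.* Let $\varepsilon_0=C\sqrt{\ell/d}$, with $C$ large enough that $\|H\|/n\le\varepsilon_0$ in (F3). Put $a(\tau)=\max_x|F_\tau(x)|$.

For $1\le s=|\tau|\le3\ell+1$, take $q=\lceil10\ell/s\rceil$. Applying (1) to $2q$ copies of the tree gives $\mathbb E|F_\tau(x)|^{2q}\le(\varepsilon_0/e)^{2qs}$. By Markov's inequality, $|F_\tau(x)|\le\varepsilon_0^s$ except with probability $n^{-20}$. There are $O(n^7)$ pairs $(\tau,x)$, so we may assume that $a(\tau)\le\varepsilon_0^{|\tau|}$ whenever $|\tau|\le3\ell+1$.

Larger trees need no further randomness. Let $h(\tau)\ge a(\tau)$ be the maximum, over the two sides, of $(\sum_x|F_\tau(x)|^2)^{1/2}$. We show by induction that $h(\tau)\le(2\varepsilon_0)^{|\tau|}$ whenever $|\tau|>\ell$.

- If $|\tau_2|>\ell$, use $h(\tau)\le a(\tau_1)\,\varepsilon_0\,h(\tau_2)\,a(\tau_3)$. The case $|\tau_3|>\ell$ is symmetric.
- If only $\tau_1$ has size greater than $\ell$, use $h(\tau)\le2h(\tau_1)\,a((\bullet,\tau_2,\tau_3))$. The last tree has size at most $2\ell+1$.
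- Otherwise $|\tau|\le3\ell+1$, and $h(\tau)\le\sqrt n\,\varepsilon_0^{|\tau|}\le(2\varepsilon_0)^{|\tau|}$.

Hence
$$a(\tau)\le(2\varepsilon_0)^{|\tau|}\quad\text{for every }\tau.\tag{2}$$

For a tensor-valued function $F$ on one side, let $o(F)^2=\sup_{|z|=1}n^{-1}\sum_x(z\cdot F(x))^2$. The Cauchy–Schwarz inequality gives $o(F\otimes F')\le\max_x|F(x)|\,o(F')$. Applying $H/n$ multiplies $o$ by at most $\varepsilon_0$. Since $\|G\|\le2$, we have $o(b)\le3/\sqrt{m_1}$. Induction with (2) gives
$$o(F_\tau)\le3(2\varepsilon_0)^{|\tau|}/\sqrt{m_1}.\tag{3}$$

*Averages.* On either side, let $Q=n^{-1}\sum_xF_\tau(x)\otimes F_{\tau'}(x)$ and $s=|\tau|+|\tau'|$. This is a sum over labelings of a tree with $s$ edges, now with a free root.

Suppose $s\le\ell$. Take $q=\lceil10\ell/(s+1)\rceil$ and $N'=2q(s+1)\le24\ell$. Expand $\mathbb E|Q-\mathbb E_GQ|^{2q}$ over labelings of $2q$ copies of the tree. The expectation over $G$ has absolute value at most $4^q$. It vanishes unless every copy shares a label with another copy.

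So the intersection graph of the copies has a rooted spanning forest with $g\ge q$ edges. For each of the $g$ non-root copies, record one of its vertices and an equally labeled vertex of its parent copy. There are at most $\binom{2q}g((s+1)N')^g$ possible records. Gluing the recorded vertices gives a forest with $2q-g$ components. Its root labels contribute $n^{2q-g}$, against the prefactor $n^{-2q}$. By (1),
$$\mathbb E|Q-\mathbb E_GQ|^{2q}\le\Big(\frac{16(s+1)N'}n\Big)^q\big(2\sqrt{N'/d}\big)^{2qs}.$$
By Markov's inequality, $|Q-\mathbb E_GQ|\lesssim\sqrt{\ell/n}\,\varepsilon_0^s$ except with probability $n^{-20}$. Take a union bound over the $O(n^4)$ pairs of trees.

Replacing $G$ by $G\rho$ applies an orthogonal map, also written $\rho$, to each tensor. This map fixes $\mathbb E_GQ$. Therefore, with $\varepsilon=4\varepsilon_0$,
$$|\rho Q-Q|\lesssim\sqrt{\ell/n}\;\varepsilon^{s}\quad\text{for all }\rho\in O(k).\tag{4}$$
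For $s>\ell$, (4) follows directly from (2), because $2^s\ge\sqrt n$.

*The spaces.* Let $F_\tau^\omega$ be $F_\tau$ with $G\omega$ in place of $G$. On each side, take the functions
$$f(\omega)_x=\sqrt{m_1/n}\sum_\tau z_\tau\cdot F^\omega_\tau(x)\qquad\text{with}\qquad\|f\|:=3\inf\sum_\tau\varepsilon^{|\tau|}|z_\tau|<\infty .$$
The infimum is over all such representations. This is a quotient of a weighted $\ell^1$ sum, hence a Banach space.

Property 1 follows from (2) and (3). Property 2 uses only the leaf. For property 3, suppose $h,g,f$ are single terms with trees $\tau_i$ and coefficients $z_i$. Then $h\circ H(g\circ f)$ is the single term with tree $(\tau_1,\tau_2,\tau_3)$ and coefficient $m_1z_1\otimes z_2\otimes z_3$. This gives the first inequality once $\eta\ge m_1\varepsilon$. The second follows from (2) for $(\bullet,\tau_2,\tau_3)$ and $|b|\ge1/2$. The third follows from $\|H\circ(\bar h\bar g^\top)\|\le\|H\|\|\bar h\|_\infty\|\bar g\|_\infty$. Finally, $f\mapsto f^\rho$ acts orthogonally on the coefficients, so (4) gives property 4. ∎

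From now on we work on this event and, when $G$ is present, on the events in (F1) and (F2).

## 3. Least squares in the invariant norm

A *frame* is a linear map $F$ from a Euclidean space to $\mathcal A$ or $\mathcal A'$, with the operator norm. Its value $\bar F$ is a matrix with $\|\bar F\|\le\|F\|$. Thus $U_\star$, $V_\star$ and $\mathbf G$ are frames of norm at most $3$. Write
$$\langle F,F'\rangle=\bar F^\top\bar F',\qquad F^\perp=F-U_\star\langle U_\star,F\rangle,$$
with $V_\star$ in place of $U_\star$ on the column side.

A *kernel* is an element $Z=\sum h\otimes g$ of the projective tensor product of two of these spaces. Its norm is $\|Z\|=\inf\sum\|h\|\|g\|$, and its value is $\bar Z=\sum\bar h\bar g^\top$. By property 1,
$$\|\bar Z\|_*+(n/m)\|\bar Z\|_{\max}\lesssim\|Z\|.\tag{5}$$

We use the following multilinear operations. On values, each is the ordinary matrix operation.

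- For frames $F,F'$ and a matrix $D$, the kernel $FDF'^\top$ has norm at most $\|F\|\|D\|_*\|F'\|$.
- For $Z=\sum h\otimes g\in\mathcal A\otimes\mathcal A'$, the operator $W=H\circ Z$ is $Wf=\sum h\circ H(g\circ f)$. Its transpose is $W^\top f=\sum g\circ H^\top(h\circ f)$. Both have norm at most $\eta\|Z\|$, as does the matrix $\bar W=H\circ\bar Z$.
- For a kernel $P=\sum f\otimes f'$ on the appropriate side, set $PW=\sum f\otimes W^\top f'$ or $WP=\sum Wf\otimes f'$. These have norm at most $\eta\|P\|\|Z\|$.
- The kernel $ZFF'^\top:=\sum h\otimes F'\langle F,g\rangle$ has norm at most $\|Z\|\|F\|\|F'\|$.

All statements in this section also hold with rows and columns exchanged.

**Lemma 4.** Let $U$ have orthonormal columns. Let $P$ and $R$ be kernels with values $UU^\top$ and $(I-UU^\top)M$, and suppose $\eta\|P\|\le1/2$. Then the equation
$$Z=R-P(H\circ Z)\tag{6}$$
has a unique solution, and $\|Z\|\le2\|R\|$. The minimizer $V$ of $\|\mathcal P_\Omega(M-UV^\top)\|_F$ is unique. With $W=H\circ Z$, it satisfies
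$$V=(M+\bar W)^\top U,\qquad M-UV^\top=\bar Z .$$

**Proof.** The right side of (6) is a contraction in $Z$. Define $V$ by the displayed formula. Taking values in (6) gives $\bar Z=M-UV^\top$ and $U^\top(\bar Z+\bar W)=0$. The latter is the normal equation.

If the minimizer were not unique, some nonzero $u$ in the range of $U$ would vanish on the observed positions of some column $j$. Then $H_{\cdot j}\circ u=-u$. Writing $P=\sum f\otimes f'$, we get
$$u=-\sum\bar f\,\big(H^\top(\bar f'\circ u)\big)_j .$$
Since $u=\bar Pu$, the vector $u$ is the value of some element of $\mathcal A$. The infimum $N$ of the norms of such elements is positive by property 1. Property 3 gives $N\le\eta\|P\|N\le N/2$, a contradiction. ∎

For $k=r$, the *graph of $K$* is the range of $U_\star+\bar K$, where $K$ is a frame with $\langle U_\star,K\rangle=0$.

**Lemma 5.**

(a) If $\|F\|\le\sigma_r/2$, then the range of $V_\star\Sigma+\bar F$ is the graph of a frame $K^+$ with $\|K^+\Sigma\|\lesssim\|F\|$.

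(b) Suppose the current ALS factor spans the graph of $K$. Put $N=\max(1,\|K\|)$ and $\gamma=\|K\Sigma\|$. Assume $\eta rN^2\le c$ and $\eta rN^3\gamma\le c\sigma_r$. Then the next minimizer is unique, and the resulting nuclear-norm error is $O(rN^2\gamma)$. The new factor spans the graph of a frame $K^+$ with $\|K^+\Sigma\|\lesssim\eta rN^3\gamma$.

**Proof.** (a) Put $E=\langle V_\star,F\rangle$ and $K^+=F^\perp(\Sigma+E)^{-1}$. Then $V_\star\Sigma+F=(V_\star+K^+)(\Sigma+E)$, and $K^+\Sigma=F^\perp(I+\Sigma^{-1}E)^{-1}$.

(b) Let $Y=U_\star+K$ and $\Gamma=\langle Y,Y\rangle\succeq I$. Apply Lemma 4 with
$$P=Y\Gamma^{-1}Y^\top,\qquad R=-\big(K\Sigma-Y\Gamma^{-1}\langle Y,K\Sigma\rangle\big)V_\star^\top .$$
Here $\|P\|\lesssim rN^2$ and $\|R\|\lesssim rN^2\gamma$. The error bound follows from (5). The new factor has the same range as the value of $V_\star\Sigma+W^\top Y$, so (a) applies. ∎

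## 4. Proof of Theorem 1

Scale so that $\sigma_1=1$. The kernel $\mathbf M=U_\star\Sigma V_\star^\top$ has norm at most $9r$. Hence $W_\star=H\circ\mathbf M$ has norm at most $w:=9\eta r$.

### Spectral start

Omit $G$ and take $m=\mu r$. The hypothesis makes $w/\sigma_r$ smaller than any prescribed constant.

Consider subspace iteration with the fixed matrix $p^{-1}\mathcal P_\Omega M=M+\bar W_\star$, started at $U_\star$. By Lemma 5(a) and induction, every iterate is the graph of a frame with $\|K\Sigma\|\lesssim w$, and so with $\|K\|\le1$.

Since $\|\bar W_\star\|\le w$, Weyl's and Wedin's inequalities show that $M+\bar W_\star$ has a gap after its $r$-th singular value, and that its top left singular subspace is close to the range of $U_\star$. The row-side iterates therefore converge to that subspace.

The values of elements of $\mathcal A$ form a finite-dimensional space, on which the quotient norm is equivalent to the Euclidean norm. So the limit is also the graph of a frame with $\|K\Sigma\|\lesssim w$. Lemma 5(b), with $N=1$, now halves $\gamma$ at every step. This proves part (b).

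### Random start

**Parameters.** Put $T=\lceil2\log n/\log d\rceil$ and $D=4w\sqrt d=O(mr\sqrt\ell)$. Let $\Lambda=\nu^{C'T}$, with $C'$ a large absolute constant. Then
$$\Lambda\ge\max\big\{6^{T+1},\ (\zeta/\beta)(2\kappa)^T,\ 2D^{T+1},\ \kappa\big\}.$$
The hypothesis and $d\le n$ give $\log d\ge C^2\log\nu$ and $\log\Lambda\le3C'C^{-2}\log d$. So, for large $C$,
$$\zeta\le w\le d^{-1/3}\le\Lambda^{-20}.$$
Put $x_t=\zeta/w^t$, and let $t_*$ be the first $t$ with $x_t>\Lambda^{-3}$. Then $1\le t_*\le T$.

We write each step as going from rows to columns. At odd steps everything is transposed.

**The pure-noise iteration.** Let $\Xi_0=\mathbf G$ and $\Xi_{t+1}=W_\star^\top\Xi_t/w$, so that $\|\Xi_t\|\le3$. We claim that, except with probability $n^{-11}$,
$$\sigma_r(\bar\Xi_t)\ge1/\Lambda\qquad(t<t_*).\tag{7}$$
If $p>1/2$, then $x_1=\sqrt p/(9r)>\Lambda^{-3}$. So $t_*=1$, and (F1) suffices.

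Suppose $p\le1/2$. We have $|M_{ij}|\le\mu r/n$ and $\|M\|_F\ge1$, so Chernoff's bound gives $\|\bar W_\star\|_F^2\ge n/(8d)$ except with probability $e^{-n/8}$. Since $\|\bar W_\star\|\le w$, at least $n/D^2$ singular values of $\bar W_\star$ are at least $1/(4\sqrt d)=w/D$. Moreover,
$$\bar\Xi_t^\top\bar\Xi_t=G^\top(\bar W_\star\bar W_\star^\top/w^2)^tG,$$
and $\bar W_\star$ is independent of $G$. Apply (F1) on the span of those singular vectors, whose dimension is at least $n^{4/5}\ge16r$. This gives $\sigma_r(\bar\Xi_t)\ge D^{-t-1}/2$ for all $t$, which proves (7).

**Symmetry.** Take $\rho=-I$, and put $F^{\rm ev}=(F+F^\rho)/2$. Property 4 gives
$$\|\langle U_\star,F\rangle\|\le\|F^{\rm ev}\|+2\zeta\|F\|,\tag{8}$$
and likewise with $V_\star$.

**Induction.** We construct frames $X_t$ whose values span the ALS factors, starting from $X_0=\mathbf G$. With $A_t=\langle U_\star,X_t\rangle$, we prove:

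1. $\|X_t^{\rm ev}\|+\|A_t\|\le6^{t+1}x_t\le\Lambda x_t$ for $t\le t_*$;
2. $\sigma_r(A_t)\ge\beta/(2\kappa w)^t\ge x_t/\Lambda$ for $t\le t_*$;
3. $\|X_t-\Xi_t\|\le4t\Lambda^{-2}$ for $t<t_*$.

At $t=0$ these follow from $\mathbf G^{\rm ev}=0$, (8) and (F2).

Let $t<t_*$, and drop the index from $X_t$ and $A_t$. By claim 3 and (7), $\|X\|\le4$ and $\Gamma:=\langle X,X\rangle\succeq(2\Lambda)^{-2}I$. Take
$$P=X\Gamma^{-1}X^\top,\qquad R=\mathbf M-X\Gamma^{-1}A^\top\Sigma V_\star^\top .$$
Then $\|P\|\lesssim r\Lambda^2$ and $\|R-\mathbf M\|\lesssim r\Lambda^3x_t\le r$. Lemma 4 applies and gives
$$\|Z\|\lesssim r,\qquad\|Z-\mathbf M\|\lesssim r(\Lambda^3x_t+\Lambda^2w).\tag{9}$$

Next we compare $Z$ with $Z^\rho$. Since $\mathbf M^\rho=\mathbf M$, we have $\|R^\rho-R\|\lesssim r\Lambda^3x_t$. The same bound holds for
$$P^\rho-P=2X^{\rm ev}\Gamma^{-1}(X^\rho)^\top-2X\Gamma^{-1}(X^{\rm ev})^\top .$$
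Equation (6) gives
$$Z^\rho-Z=(R^\rho-R)-(P^\rho-P)(H\circ Z^\rho)-P\big(H\circ(Z^\rho-Z)\big).$$
Therefore $\|Z^\rho-Z\|\lesssim r\Lambda^3x_t$.

By Lemma 4 we may take
$$X_{t+1}=V_\star\Sigma A/w+F,\qquad F=W^\top X/w,\qquad\|F\|\lesssim1 .$$
We have $F^{\rm ev}=W^\top X^{\rm ev}/w+(W^\rho-W)^\top X^\rho/(2w)$. Together with (8), this gives
$$\|F^{\rm ev}\|+\|\langle V_\star,F\rangle\|\lesssim\Lambda^3x_t\le\Lambda^{-17}x_{t+1}.$$
Claims 1 and 2 at $t+1$ now follow from
$$A_{t+1}=\Sigma A/w+\langle V_\star,F\rangle,\qquad X_{t+1}^{\rm ev}=V_\star\Sigma A/w+F^{\rm ev}.$$
If $t+1<t_*$, then $x_{t+1}\le\Lambda^{-3}$ and $x_t\le w\Lambda^{-3}$. By (9),
$$\|X_{t+1}-\Xi_{t+1}\|\le\|X_t-\Xi_t\|+3\Lambda x_{t+1}+O(\Lambda^2w)\le4(t+1)\Lambda^{-2}.$$
This completes the induction.

**Conclusion.** At time $t_*$ the factor spans the graph of $K=F^\perp A_{t_*}^{-1}$, where $F$ comes from the last step above. By claim 2, $\|K\|\lesssim\Lambda/x_{t_*}\le\Lambda^4$.

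Lemma 5(b) applies, because $w\Lambda^{16}\le\Lambda^{-4}\le\Lambda^{-3}\sigma_r$. After one more step, $\gamma\le\sigma_r$ and $N=1$. Each later step multiplies $\gamma$ by $O(w)\le d^{-1/4}$. Thus
$$\|M-M_t\|_*\lesssim r\,d^{-(t-t_*-2)/4}\sigma_r\qquad(t\ge t_*+2).$$
Since $t_*+2\le5\log n/\log d$ and $r\le\sqrt n$, part (a) follows. ∎

## 5. Proof of Theorem 2

Here the singular directions are learned at different times. We must show that learning the large ones does not destroy the overlap, of order $n^{-1/2}$, with the small ones. To do this we track the symmetry of the iterates under every reflection of $\mathbb R^k$.

### Setup

Define
$$S_t=\Sigma/\sqrt{\lambda_t},\qquad\Theta_t=(I+S_t^2)^{1/2},\qquad\alpha_t=\operatorname{tr}(S_t\Theta_t^{-2}).$$
Then $S_0\preceq I$ and $\alpha_{t-1}\le2\alpha_t$. Summing geometric series gives $\sum_{t\ge0}\alpha_t\le6r\ell$, whatever $\Sigma$ is.

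Put $w_t=C_1\eta\alpha_t$ and $\chi=1+\zeta/\beta\lesssim m\sqrt{r\ell}/\delta$. The absolute constant $C_1$ is fixed after Step 5, and implicit constants do not depend on it. Taking $C$ large in terms of $C_1$ in the hypothesis ensures
$$\chi\sum_tw_t\le c,\qquad\chi rw_t\le\alpha_t,\qquad\eta k\le c,\qquad\beta\ge1/n.\tag{10}$$

We will represent the range of $U_t$ as the range of the value of
$$X_t=(U_\star+K_t)A_t+B_t,\qquad\langle U_\star,K_t\rangle=0,\quad\langle U_\star,B_t\rangle=0 .$$
Here $K_t$ is a frame on $\mathbb R^r$, $B_t$ is a frame on $\mathbb R^k$, and $A_t$ is an $r\times k$ matrix. Initially $K_0=0$, $A_0=U_\star^\top G$ and $B_0=\mathbf G^\perp$.

### A norm that measures loss of symmetry

For a unit vector $a\in\mathbb R^k$, let $\rho=I-2aa^\top$. Let $\rho$ act trivially on the signal space $\mathbb R^r$, which we keep distinct from $\mathbb R^k$ even when $k=r$. Define
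$$F^a=F^\rho\rho\ \ \text{(frames)},\qquad D^a=\rho D\rho\ \ \text{(matrices)},\qquad Z^a=Z^\rho\ \ \text{(kernels)}.$$
These maps are isometries. They fix $U_\star$, $V_\star$, $\mathbf G$ and all matrices on $\mathbb R^r$. For any of these objects, set
$$s_t(a)=\zeta+\max_{u\le t}|\Theta_uA_ua|,\qquad[F]_t=\|F\|+\sup_{|a|=1}\frac{\|F^a-F\|}{s_t(a)} .$$
These norms are complete and nonincreasing in $t$. For matrices, $[\cdot]_{t,*}$ denotes the version with the nuclear norm. Since $B_0^a-B_0=2U_\star A_0aa^\top$, we have $[B_0]_0\le15$.

**Product rule.** Every multilinear bound of §3, and the bounds for matrix products and $\langle\cdot,\cdot\rangle$, holds for $[\cdot]_t$ up to a factor $2$.

Indeed, these operations commute with $F\mapsto F^a$, except for the two that involve $\langle\cdot,\cdot\rangle$. By property 4, those two commute with it up to an error of $\zeta$ times the product of the norms. Now telescope, and use $s_t(a)\ge\zeta$. The resolvent identity also gives $[D^{-1}]_t\le\|D^{-1}\|+\|D^{-1}\|^2[D]_t$.

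### The induction

Assume the representation holds up to time $t$, and that for all $u<t$ and all unit vectors $a$,
$$[K_{u+1}\Theta_u-K_u\Theta_u^{-1}]_u+[B_{u+1}-B_u]_u\lesssim w_u,\tag{11}$$
$$A_{u+1}=\Theta_u\big((I+E_u)\Theta_uA_u+b_u\big),\qquad\|E_u\|\lesssim w_u,\quad|b_ua|\lesssim w_us_u(a).\tag{12}$$
The constants are those produced in Step 6. We bound the residual at time $t$, and then prove (11) and (12) for $u=t$. Omitted time indices mean $t$.

**Step 1: the frames stay well conditioned.** Since $\|\Theta_u^{-1}\|\le1$, (10) and (11) give $[K]+[B-B_0]\le1/4$. Let $Y=(U_\star+K,\ B)$, a frame on $\mathbb R^r\oplus\mathbb R^k$, and let $\Gamma=\langle Y,Y\rangle$. By (F1),
$$[Y]+[\Gamma]\lesssim1,\qquad\Gamma\succeq I/16 .$$
In particular, $\bar X=\bar YJ$ has full column rank, where $J=\binom AI$.

**Step 2: the noise in $A$ is multiplicative.** Let $\mathcal V$ be the row space of $A_0$. For a unit vector $a\in\mathcal V$, put $\varphi_u=|\Theta_uA_ua|$, so that $\varphi_0\ge\beta$.

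Let $v<t$, and suppose $\varphi_v\ge\varphi_u/2$ for all $u\le v$. Then $s_v(a)\le2\chi\varphi_v$, and (12) gives $\varphi_{v+1}\ge(1-O(\chi w_v))\varphi_v$. By (10), any product of these factors is at least $1/2$. So the supposition holds for all $v\le t$, by induction.

Thus $\Theta_uA_u$ maps $\mathcal V$ bijectively onto $\mathbb R^r$, and $|b_ua|\lesssim\chi w_u|\Theta_uA_ua|$ on $\mathcal V$. Consequently, for $u<t$,
$$A_{u+1}=\Theta_u(I+\tilde E_u)\Theta_uA_u\ \text{ on }\mathcal V,\qquad\|\tilde E_u\|\lesssim\chi w_u.\tag{13}$$

**Step 3: the large directions have been learned.** We claim that
$$S_t=A_tx+x'\qquad\text{for some matrices with }\|x\|_*+\|x'\|_*\lesssim\alpha_t.\tag{14}$$
For $t=0$, take $x=0$. For $t\ge1$ it suffices to decompose $S_{t-1}$, since $S_t=e^{1/(2\ell)}S_{t-1}$.

Let $j$ be the number of diagonal entries of $S_{t-1}$ that are at least $e$. If $j=0$, again take $x=0$. Otherwise use subscripts $+$ and $-$ for the first $j$ and last $r-j$ coordinates.

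Let $A_0^\dagger:\mathbb R^r\to\mathcal V$ be the pseudoinverse, so that $\|A_0^\dagger\|\le n$. By induction from (13),
$$A_uA_0^\dagger\binom{I_j}0=\binom{I_j}{L_u}D_u,$$
where $L_0=0$, $D_0=I$, and
$$L_{u+1}=\Theta_{u-}\big(\Theta_{u-}L_u\Theta_{u+}^{-1}+O(\chi w_u)\big)\Theta_{u+}^{-1},\qquad D_{u+1}=\Theta_{u+}\big(I+O(\chi w_u)\big)\Theta_{u+}D_u .$$
The error terms are in spectral norm. The induction maintains $\|L_u\|\le1$, by (10) and $\|\Theta_{u-}\|\|\Theta_{u+}^{-1}\|\le1$.

Since $S_0\preceq I$, we have $t-1\ge2\ell$. For the $\ell$ times $t-1-\ell\le u\le t-2$, we have $\Theta_{u+}^2\succeq eI$. Hence $\|D_{t-1}^{-1}\|\le2e^{-\ell}\le2/n$.

Now write $S_\pm$ and $\Theta_\pm$ for the blocks at time $t-1$. Take $x=\big(A_0^\dagger\binom{I_j}0D_t^{-1}S_+,\ 0\big)$. Then
$$S_{t-1}-A_tx=\begin{pmatrix}0&0\\-L_tS_+&S_-\end{pmatrix}.$$
The last step of the two recursions, together with $\|\Theta_-\|\lesssim1$ and $\|\Theta_+^{-1}S_+\|\le1$, gives
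$$\|x\|_*\lesssim\|\Theta_+^{-1}\|_*,\qquad\|L_tS_+\|_*\lesssim\|\Theta_+^{-1}\|_*+r\chi w_{t-1}.$$
Finally, $\|\Theta_+^{-1}\|_*+\|S_-\|_*\lesssim\alpha_{t-1}$ by the choice of $j$. With (10), this proves (14).

**Step 4: the residual.** For the rest of this iteration, divide $M$ and $V_t$ by $\sqrt{\lambda_t}$. Thus $M=U_\star SV_\star^\top$, and the damping is $1$.

Let $\mathsf O$ be the orthogonal projector onto the range of $J$. Then $\mathsf O^a$ projects onto the range of $J^a=\binom{A\rho}I$. Both $J$ and $J^a$ have singular values at least $1$, so
$$\|\mathsf O^a-\mathsf O\|\le\|J^a-J\|=2|Aa|\le2s_t(a).$$
Hence $[\mathsf O]\lesssim1$, and
$$\Pi:=J(J^\top\Gamma J)^{-1}J^\top=\mathsf O(\mathsf O\Gamma\mathsf O+I-\mathsf O)^{-1}\mathsf O\quad\text{satisfies}\quad[\Pi]\lesssim1.\tag{15}$$
The kernel $P=Y\Pi Y^\top$ has value $U_tU_t^\top$, and $[P]\lesssim k$.

For a frame $F$, put $\mathcal RF=F-Y\Pi\langle Y,F\rangle$. Its value is $(I-\bar P)\bar F$, and $[\mathcal RF]\lesssim[F]$.

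Let $y=(I-\mathsf O)\binom S0$. By (14), $\binom S0=Jx+\binom{x'}{-x}$, so $\|y\|_*\lesssim\alpha_t$. Write $\binom S0=y+Jz$. Then $-z$ is the lower block of $y$, and
$$y^a-y=(\mathsf O-\mathsf O^a)y+(I-\mathsf O^a)(J-J^a)z .$$
This has nuclear norm at most $4|Aa|\,\|y\|_*$. Thus $[y]_*\lesssim\alpha_t$.

We have $U_\star S=Y\binom S0-KS$ and $(\mathcal RY)J=0$. So the kernel
$$R=(\mathcal RY)\,y\,V_\star^\top-(\mathcal RK)\,S\,V_\star^\top$$
has value $(I-\bar P)M$. Its second term vanishes at $t=0$. For $t\ge1$, (11) gives
$$K_tS_{t-1}=K_{t-1}\Theta_{t-1}^{-2}S_{t-1}+F,\qquad[F]\lesssim w_{t-1}.$$
The matrix $\Theta_{t-1}^{-2}S_{t-1}$ has nuclear norm $\alpha_{t-1}$, and $F$ has $r$ columns. Therefore
$$[R]\lesssim\alpha_t+\alpha_{t-1}+rw_{t-1}\lesssim\alpha_t .$$
By (10), equation (6) is a contraction in $[\cdot]$ as well. Lemma 4 now gives a kernel $Z$ with
$$[Z]\lesssim\alpha_t,\qquad\bar Z=M-UV^\top,\qquad V=(M+\bar W)^\top U,\qquad W=H\circ Z.\tag{16}$$

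**Step 5: both updates are shifted power steps.** We claim that there is a kernel $Z'$ with $[Z']\lesssim\alpha_t$ such that, for $W'=H\circ Z'$,
$$U^+(I+V^\top V)=\big(I+(M+\bar W')(M+\bar W)^\top\big)U.\tag{17}$$
For (NG), take $Z'=Z$. The left side is then $U+UV^\top V+(\bar Z+\bar W)V=U+(M+\bar W)V$, as required.

For (PALS), we first represent the matrix $V(I+V^\top V)^{-1}V^\top$. Put
$$\hat\Theta=\operatorname{diag}(\Theta,I),\qquad N=\big(V_\star(S,\ 0)+W^\top Y\big)\hat\Theta^{-1},\qquad\hat\Gamma=\hat\Theta^{-1}\Gamma\hat\Theta^{-1}+\langle N,N\rangle .$$
Then $[N]+[\hat\Gamma]\lesssim1$. Also $\langle N,N\rangle=\operatorname{diag}(S^2\Theta^{-2},0)+O(\eta\alpha_t)$, so $\hat\Gamma\succeq I/32$.

Define $\hat\Pi$ as in (15), using $\hat\Gamma$ and $\hat J=\binom{\Theta A}I$. Since $|\Theta Aa|\le s_t(a)$, the same argument gives $[\hat\Pi]\lesssim1$.

Write $U=\bar YJD$ with $D$ invertible. Then $V=\bar N\hat JD$ and $I+V^\top V=D^\top\hat J^\top\hat\Gamma\hat JD$. So the kernel $Q=N\hat\Pi N^\top$ has value $V(I+V^\top V)^{-1}V^\top$, and $[Q]\lesssim k$.

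By the last operation listed in §3, the kernel $ZQ:=ZN(N\hat\Pi)^\top$ satisfies $[ZQ]\lesssim[Z]$. The equation
$$Z'=Z-ZQ-(H\circ Z')Q$$
is a contraction by (10), so its solution has $[Z']\lesssim\alpha_t$.

Set $U^+=U+(\bar Z+\bar W')V(I+V^\top V)^{-1}$. Then (17) holds, $M-U^+V^\top=\bar Z'$, and $U^+-U=(\bar Z'+\bar W')V$. The last identity is the normal equation of the strictly convex problem (PALS). This proves the claim.

Fix $C_1$ larger than the implicit constants in the bounds on $[Z]$ and $[Z']$. Then $W$, $W'$ and their transposes multiply $[\cdot]$ by $O(w_t)$.

**Step 6: closing the induction.** By (17), the next subspace is the range of the value of $\mathcal LX$, where
$$\mathcal LF=F+U_\star S\langle V_\star,F'\rangle+W'F',\qquad F'=V_\star S\langle U_\star,F\rangle+W^\top F .$$
Put $N_1=(V_\star S+W^\top(U_\star+K))\Theta^{-1}$, so that $[N_1]\lesssim1$. Direct expansion gives $\langle U_\star,\mathcal L(U_\star+K)\rangle=\Theta(I+E)\Theta$, where
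$$E=\Theta^{-1}S\langle V_\star,W^\top(U_\star+K)\rangle\Theta^{-1}+\Theta^{-1}\langle U_\star,W'N_1\rangle,\qquad\|E\|\lesssim w_t .$$
Define
$$\begin{aligned}
K_{t+1}&=\big(K\Theta^{-1}+(W'N_1)^\perp\big)(I+E)^{-1}\Theta^{-1},\\
b&=\Theta^{-1}S\langle V_\star,W^\top B\rangle+\Theta^{-1}\langle U_\star,W'W^\top B\rangle,\\
B_{t+1}&=B+(W'W^\top B)^\perp-K_{t+1}\Theta b .
\end{aligned}$$
Then
$$\mathcal L(U_\star+K)=(U_\star+K_{t+1})\Theta(I+E)\Theta,\qquad\mathcal LB=(U_\star+K_{t+1})\Theta b+B_{t+1}.$$
So $X_{t+1}=\mathcal LX$ has the required form, with $A_{t+1}$ as in (12).

The product rule, with $[K]\le1$ and $[B]\le16$, gives $[b]\lesssim w_t$ and then (11) for $u=t$. Finally, $b^a-b=-2baa^\top$, so
$$|ba|\le\tfrac12[b]\,s_t(a)\lesssim w_ts_t(a).$$
This proves (12) for $u=t$ and closes the induction. Step 1 at time $t+1$ shows that $U^+$ has full rank.

Undo the scaling in (16) and apply (5). The error at time $t$ is at most a constant times
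$$\sqrt{\lambda_t}\,\alpha_t=\sum_j\frac{\lambda_t\sigma_j}{\lambda_t+\sigma_j^2}\le\sum_j\min\Big(\sigma_j,\frac{\lambda_t}{\sigma_j}\Big).$$
The only events used were those of Proposition 3, (F1) and (F2). None involves $\Sigma$ or $\lambda_0$. ∎
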